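\documentclass[a4paper,10pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\mathbf c}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\si}{\mathsf i}
\newcommand{\so}{\mathsf o}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Multi-point functions of the three-state Potts model]{Multi-point spin functions of the full-plane\\ critical three-state Potts model}
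\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized spin correlations of the critical three-state Potts model on $\Z^2$ converge to solutions of the Belavin--Polyakov--Zamolodchikov (BPZ) equations with central charge $4/5$ and weight $1/15$. The four-point function is the hypergeometric expression predicted by conformal field theory. All higher functions are the unique solutions that obey the predicted fusion rules. The proof starts from the convergence of the random-cluster loops to $\CLE_{24/5}$. We enlarge the family of spin insertions to $\Z/3\Z$ charges carried by loops of arbitrary shape, on which the Virasoro algebra acts. The defect in the BPZ equation is then shown to vanish by pairing it with an oppositely charged mirror copy.
\end{abstract}

\maketitle

\section{Background and motivation}

After the Ising model, the three-state Potts model is the basic example of a spin system whose critical point should be a minimal model of conformal field theory (CFT). In such a theory, correlation functions solve linear differential equations that come from singular vectors of the Virasoro algebra~\cite{BPZ}. Dotsenko~\cite{Do} identified the Potts spin with the field of weight $1/15$ at central charge $4/5$, which leads to an explicit four-point function~\cite{ZF}. For the Ising model, spin correlations were computed rigorously by means of free fermions~\cite{CHI}. That tool is not available for three states.

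The geometry of the critical model has recently been understood. The six-vertex height function converges to the Gaussian free field~\cite{DKLM}, and the random-cluster loops converge to conformal loop ensembles for $q=4$~\cite{ADHLM} and for $1\le q<4$~\cite{OA}. By arguments such as those of~\cite{CF}, convergence of loops yields conformal covariance, which fixes the two- and three-point functions up to constants. The three-point constant predicted in~\cite{DV} was computed in the continuum in~\cite{ACSW1}; see~\cite{CLWZ} for spin clusters. Covariance says nothing, however, about the dependence on cross-ratios. Chen and Xia~\cite{CX} determined this dependence for a two-state projection of the four-state model. For three states, neither the BPZ equations nor a formula for four or more bulk spins had been proved, to our knowledge.

In this paper, we prove the BPZ equations for any number of spins (Theorem~\ref{t.bpz}), compute the four-point function (Theorem~\ref{t.four}), and characterize all the higher functions (Theorem~\ref{t.all}).

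Our strategy resembles the charge completion of~\cite{CX}, which has two steps. First, the spins are embedded in a larger family of charged insertions, and a sum over charges cancels the unwanted connection patterns. Second, the terms that cannot be computed are shown to vanish by pairing each with an oppositely charged copy of itself, because the pair can be computed. Here the charges are taken modulo $3$, and they sit on small loops of arbitrary shape instead of balls. The term that we cannot compute is the defect in the BPZ equation. After the sum over colors, its pairing with a mirror copy involves only two consecutive loops, and it turns out to be zero. In~\cite{CX} the pair is evaluated with the Gaussian free field. We evaluate it with the conformal restriction property of the SLE loop measure.

Two ideas come from earlier work. The Virasoro action on functions of a loop is that of~\cite{BJ,GQW}; see also~\cite{CP}, and~\cite{Doy} for an earlier approach to the stress tensor of CLE. The principle that reflection positivity removes singular vectors goes back to~\cite{FQS}. The Hermitian form of~\cite{GQW} is indefinite. The new point is that the same operators are also adjoint for a two-loop form, which is positive because the number of colors is an integer.

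\section{Setting and main results}

Let $\phi_\delta$ be the random-cluster measure on $\delta\Z^2$ with $q=3$ and $p_{\mathrm c}=\sqrt3/(1+\sqrt3)$. It is unique~\cite{DST}. Give each open cluster an independent uniform color among the cube roots of unity. The resulting spin field $\sigma$ is the critical three-state Potts model, and we write $\E_\delta$ for its expectation. We identify $\mathbb R^2$ with $\C$, and write $\sigma_x$ for the spin at a vertex nearest to $x$.

Let $x_1,\dots,x_n$ be distinct points carrying charges $\xi\in\{\pm1\}^n$. Summing over the colors gives
\begin{equation}\label{e.FK}
\E_\delta\big[\sigma_{x_1}^{\xi_1}\cdots\sigma_{x_n}^{\xi_n}\big]=\phi_\delta[\cN],\qquad \cN:=\{\text{every cluster has total charge in }3\Z\}.
\end{equation}
We therefore assume throughout that $\sum_i\xi_i\in3\Z$. We set
\[
\varrho(\delta):=\E_\delta[\sigma_0\bar\sigma_1],\qquad \cc:=\tfrac45,\qquad h:=\tfrac1{15},\qquad \Delta:=2h,\qquad x_{ij}:=x_i-x_j.
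\]

The Virasoro algebra has the relations
\begin{equation}\label{e.vir}
[L_m,L_k]=(m-k)L_{m+k}+\tfrac{\cc}{12}(m^3-m)\mathbf 1_{m+k=0}.
\end{equation}
The weight $h$ is the entry $(2,3)$ of the Kac table. Hence there is a unique real combination $\chi=L_{-1}^6+\cdots$ of ordered words in $L_{-1},L_{-2},\dots$ of total degree $-6$ such that $\chi|h\rangle$ is a singular vector of the Verma module~\cite{IK}. Let $\chi^{(i)}$ be the differential operator obtained from $\chi$ by replacing each $L_{-k}$ with
\[
D^{(i)}_{-k}:=\sum_{j\ne i}\Big(\frac{(k-1)h}{(x_j-x_i)^k}-\frac{1}{(x_j-x_i)^{k-1}}\,\partial_{x_j}\Big),
\]
where $\partial_{x_j}$ is the holomorphic derivative. Our main result is the following.

\begin{theorem}\label{t.bpz}
For every $n\ge2$ and every $\xi$, the limit
\[
G_\xi(x_1,\dots,x_n):=\lim_{\delta\to0}\varrho(\delta)^{-n/2}\,\E_\delta\big[\sigma_{x_1}^{\xi_1}\cdots\sigma_{x_n}^{\xi_n}\big]
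\]
exists, locally uniformly in distinct points. It is positive and real-analytic, and it satisfies $G_\xi(x)=\prod_i|\varphi'(x_i)|^\Delta\,G_\xi(\varphi(x))$ for every M\"obius map $\varphi$. Moreover,
\begin{equation}\label{e.bpz}
\chi^{(i)}G_\xi=0\quad\text{and}\quad\overline{\chi^{(i)}}\,G_\xi=0,\qquad 1\le i\le n.
\end{equation}
\end{theorem}

Covariance gives $G_{+-}=|x_{12}|^{-4/15}$ and $G_{+++}=\mathsf C\,|x_{12}x_{13}x_{23}|^{-2/15}$ for some $\mathsf C>0$.

\begin{theorem}\label{t.four}
We have $\mathsf C^2=\dfrac{\Gamma(1/5)\,\Gamma(3/5)^3}{\Gamma(4/5)\,\Gamma(2/5)^3}$. With $z=\dfrac{x_{12}x_{34}}{x_{13}x_{24}}$,
\begin{equation}\label{e.four}
G_{+-+-}(x)=\frac{\big|{}_2F_1(-\frac15,\frac25;\frac35;z)\big|^2+\frac{\mathsf C^2}{4}\,|z|^{4/5}\,\big|{}_2F_1(\frac15,\frac45;\frac75;z)\big|^2}{|x_{13}x_{24}\,z(1-z)|^{4/15}}.
\end{equation}
\end{theorem}

The value $\mathsf C\approx1.0924$ agrees with~\cite{DV,ACSW1}; we do not use their formula. By~\eqref{e.FK}, the function~\eqref{e.four} is also the limit of the normalized probability that the four points are connected according to one of the patterns $1234$, $12|34$, $14|23$.

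\begin{theorem}\label{t.all}
Put $w=x_{12}$. Near any point where $w=0$ and $x_2,\dots,x_n$ are distinct,
\begin{equation}\label{e.ope}
G_\xi=\begin{cases}
|w|^{-4/15}A+|w|^{8/15}A',\quad A|_{w=0}=G_{\xi_3\dots\xi_n}(x_3,\dots,x_n),&\text{if }\xi_1=-\xi_2,\\[2pt]
|w|^{-2/15}A+|w|^{16/15}A',\quad A|_{w=0}=\mathsf C\,G_{-\xi_2,\xi_3\dots\xi_n}(x_2,\dots,x_n),&\text{if }\xi_1=\xi_2,
\end{cases}
\end{equation}
with $A,A'$ real-analytic and $G_\emptyset=1$. The same holds for every other pair of points. Conversely, $(G_\xi)$ is the only family of real-analytic functions that is covariant under the maps $x\mapsto\lambda x+b$, solves~\eqref{e.bpz}, and has these expansions.
\end{theorem}

The expansions~\eqref{e.ope} are the fusion rules of the three-state Potts minimal model. In this sense, Theorem~\ref{t.all} identifies every spin correlation with its CFT counterpart. We do not give a closed formula for $n\ge5$.

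\begin{remark}
The three theorems rest on the convergence of loops proved in the preprint~\cite{OA}, which we use as a black box. It is stated, with our other main inputs, in Theorems~\ref{t.cle} and~\ref{t.loop}.
\end{remark}

We write $\Lambda_r(x)=x+[-r,r]^2$. On the lattice, we freely use the FKG inequality, the RSW estimates, and the mixing property~\cite{DST,DM}. The last says that changing the boundary conditions on $\Lambda_R$ multiplies the probability of an event in $\Lambda_r$, $r\le R/2$, by a factor $\exp(O((r/R)^\alpha))$. Here and below, $\alpha>0$ is a constant that may change from line to line.

\section{Proof of Theorem~\ref{t.bpz} modulo some results}

A loop \emph{surrounds} the points about which it has nonzero winding number. These points form one \emph{side} of the loop, and the rest of its complement forms the other. The \emph{outer boundary} $\eta_\ell$ of a loop $\ell$ is the boundary of the unbounded component of $\C\setminus\ell$.

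\begin{theorem}[\cite{OA,GMQ,She}]\label{t.cle}
The interface loops of $\phi_\delta$ converge in law to the whole-plane nested $\CLE_{24/5}$, denoted by $\boldsymbol\Gamma$. That is, in a suitable coupling, the loops of either collection with spherical diameter above any fixed $\eps$ are matched one-to-one with loops of the other, at vanishing uniform distance. The law of $\boldsymbol\Gamma$ is M\"obius invariant. Given one of its loops, each complementary component that the loop surrounds carries an independent nested $\CLE_{24/5}$, whose law is conformally invariant.
\end{theorem}

On the lattice, one side of each loop is primal and the other is dual. The types alternate along nested loops. By self-duality, the one remaining global choice becomes a fair coin independent of $\boldsymbol\Gamma$. Two loops bound the same open cluster exactly when each lies on the primal side of the other and no loop separates them. We take this as the definition of clusters in the continuum, color the clusters independently, and write $\col(\ell)$ for the color of the cluster bounded by $\ell$.

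Nesting can be read from the winding numbers about a countable dense set of points. Hence the colored loops converge as well. Their limit is invariant under M\"obius maps and reflections, and we denote its expectation by $\E$.

For a Jordan curve $\eta$ surrounding $0$, let $f$ and $g$ be the conformal maps from the interior and exterior of the unit circle to those of $\eta$. They are normalized by $f(0)=0$, $g(\infty)=\infty$ and $f'(0),g'(\infty)>0$. With $\mathcal S$ the Schwarzian derivative, set
\[
P_k(\eta):=\Res_{z=0}\,z^{k+1}\,\mathcal S[f^{-1}](z),\qquad k\in\Z .
\]
Note that $P_k=0$ for $k\ge-1$.

\begin{theorem}[\cite{ACSW2,Zh,BJ,GQW}]\label{t.loop}
The intensity measure $\mu$ of the outer boundaries of the loops of $\boldsymbol\Gamma$ is a multiple of the $\SLE_{10/3}$ loop measure. Let $\varphi_t$ be the flow of the vector field $\lambda z^{k+1}$, where $\lambda\in\C$ and $k\le-1$. On curves that surround $0$ and lie in a fixed compact subset of $\C\setminus\{0\}$, and for small $t$, the measure $\mu$ is the image under $\varphi_t$ of $\rho_t\,\mu$, where
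\[
\rho_t(\eta)=\exp\Big(-\frac{\cc}{6}\int_0^t\Re\big(\lambda P_k(\varphi_s\eta)\big)\,ds\Big).
\]
\end{theorem}

The first statement is from~\cite{ACSW2}. The second is Zhan's conformal restriction formula~\cite{Zh}, with central charge $\cc(10/3)=4/5$, written in the infinitesimal form of~\cite{BJ,GQW}. To fix conventions, $\log\rho_t$ equals $\cc/24$ times the increment of the Loewner energy when $\eta$ is smooth, and this energy has derivative $-4\Re(\lambda P_k)$ along the flow.

We now introduce the enlarged family of insertions. A \emph{test function} is a bounded measurable function $F$ of $\eta$, supported on curves for which $(f'(0),g'(\infty))$ lies in a compact subset of $(0,\infty)\times(0,\frac14)$. By Koebe's theorem, these curves lie in a compact subset of the punctured unit disk. We set $F_r(\eta):=F(\eta/r)$ and
\[
O_F:=\sum_{\ell}F(\eta_\ell)\col(\ell).
\]
The sum is over the loops whose unbounded side is primal and whose outer boundary surrounds $0$.

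Let $\cF$ be the complex span of the test functions $\psi(f'(0),g'(\infty))\,Q$, where $\psi$ is smooth and $Q$ is a polynomial in the Taylor coefficients of $f$ and $g$ and their conjugates. Fix $F^\circ=\psi^\circ(f'(0),g'(\infty))\in\cF$, with $\psi^\circ\ge0$ and $\psi^\circ>0$ on $[10^{-3},\frac15]^2$. Let $S_r(x)$ be the translate of $O_{F^\circ_r}$ to $x$. An exponent $-1$ on such an insertion means complex conjugation. With $\theta(z)=1/\bar z$, define
\begin{align*}
B(F',F)&:=\E\big[\,\overline{O_{F'}\circ\theta}\;O_F\big],\\
W_F(y)&:=\lim_{\eps\to0}\eps^{-(n-1)\Delta}\,\E\Big[O_F\prod_{j=2}^nS_\eps(y_j)^{\xi_j}\Big],
\end{align*}
where $y_2,\dots,y_n$ are distinct points outside the closed unit disk. Thus $B$ pairs an insertion with an oppositely charged mirror copy. Since the correlations are real, we may assume that $\xi_1=1$.

\begin{proof}[Proof of Theorem~\ref{t.bpz} modulo \eqref{A}, \eqref{B}, \eqref{C}, and \eqref{D}]
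In Section~\ref{s.A}, we will show that $G_\xi$ exists and is positive, continuous and covariant. We will also show that, after multiplying $F^\circ$ by a constant,
\begin{equation}\label{A}\tag{A}
\lim_{r\to0}r^{-\Delta}W_{F^\circ_r}(y)=G_\xi(0,y),\qquad \lim_{r\to0}r^{-\Delta}B(F',F_r)=\sbb(F')\,\sa(F).
\end{equation}
The first limit is locally uniform, and $\sbb(F^\circ)>0$. The functional $\sa$ is linear and rotation invariant, satisfies $\sa(F_r)=r^\Delta\sa(F)$, and is continuous in the supremum norm on each fixed support.

By reflection positivity (Section~\ref{s.B}), the form $B$ is Hermitian and nonnegative, and
\begin{equation}\label{B}\tag{B}
|W_F(y)|^2\le K(y)\,B(F,F)
\end{equation}
with $K$ locally bounded and independent of $F$.

In Section~\ref{s.C}, we will construct operators $L_k$ on $\cF$ such that
\begin{equation}\label{C}\tag{C}
\eqref{e.vir}\text{ holds for }m\ge0,\ k\in\Z,\qquad L_k(F_r)=r^k(L_kF)_r,\qquad \sa(L_0F)=h\,\sa(F).
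\end{equation}
In Section~\ref{s.D}, we will prove that, for $k\ge1$,
\begin{equation}\label{D}\tag{D}
B(F',L_{-k}F)=B(L_kF',F),\qquad W_{L_{-k}F}=D_{-k}^{(1)}W_F .
\end{equation}
The second identity is taken at $x_1=0$, in the sense of distributions in $y$.

We first claim that $\sa(L_{-k}F)=0$ for every $F\in\cF$ and $k\ge1$. By~\eqref{C} and~\eqref{D},
\[
r^{-\Delta}B\big(F^\circ,(L_{-k}F)_r\big)=r^k\cdot r^{-\Delta}B(L_kF^\circ,F_r).
\]
By~\eqref{A}, the left side tends to $\sbb(F^\circ)\sa(L_{-k}F)$ and the right side tends to $0$. This proves the claim.

Let $\chi^*$ be obtained from $\chi$ by reversing each word and replacing $L_{-k}$ with $L_k$. Using~\eqref{e.vir} with $m\ge0$ to move the nonnegative modes to the right, we can write
\[
\chi^*\chi=p(L_0)+\sum_{k\ge1}L_{-k}\,u_k,
\]
where $p$ is a polynomial and each $u_k$ is a combination of words. The same identity holds in the Verma module. So $p(h)$ is the squared norm of the singular vector $\chi|h\rangle$, which is zero. By the claim and~\eqref{C}, we get
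\begin{equation}\label{e.null}
\sa(\chi^*\chi F^\circ)=p(h)\,\sa(F^\circ)=0 .
\end{equation}

We can now compute the pairing of the defect with its mirror copy. Scale invariance gives $B(F'_r,F_r)=B(F',F_{r^2})$. Since $\chi^*\chi$ has degree zero, it commutes with dilations. Therefore \eqref{D}, \eqref{A} and~\eqref{e.null} yield
\begin{equation}\label{e.double}
B\big(\chi(F^\circ_r),\chi(F^\circ_r)\big)=B\big(F^\circ_r,\chi^*\chi(F^\circ_r)\big)=B\big(F^\circ,(\chi^*\chi F^\circ)_{r^2}\big)=o(r^{2\Delta}).
\end{equation}
By~\eqref{D}, \eqref{B} and~\eqref{e.double},
\[
\chi^{(1)}\big(r^{-\Delta}W_{F^\circ_r}\big)=r^{-\Delta}W_{\chi(F^\circ_r)}\longrightarrow0
\]
locally uniformly. With~\eqref{A}, this gives $\chi^{(1)}G_\xi=0$ as a distribution when $x_1=0$ and all $|x_j|>1$. Translations, dilations and relabeling extend this to all configurations and all $i$. The conjugate equations follow because $G_\xi$ is real.

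On translation invariant functions, $D^{(i)}_{-1}=\partial_{x_i}$. So~\eqref{e.bpz} expresses $\partial_{x_i}^6G_\xi$ and $\partial_{\bar x_i}^6G_\xi$ through derivatives of order at most $5$, with coefficients that are analytic off the diagonals. Such a system is elliptic, and hence $G_\xi$ is real-analytic.
\end{proof}

\section{Remainder of the proof of Theorem~\ref{t.bpz}}

\subsection{Derivation of (\ref{A}): charged insertions at small scales}\label{s.A}

On the lattice, a \emph{source} in a region is a sum $\sum_s g_s(\omega)\sigma_s$ over the vertices $s$ of the region, where each $g_s\ge0$ depends only on the edges in the region. In the continuum, a source is a sum $\sum_\ell g(\ell)\col(\ell)$. Here $g\ge0$ is a bounded measurable function of the loop and its primal side, supported on loops that lie in a compact subset of the region and have diameter bounded below.

If $g$ is continuous, the same sum defines a lattice source. By Theorem~\ref{t.cle}, joint moments of such sources converge, since RSW bounds all moments of the number of macroscopic loops. A general $g$ can be approximated by continuous ones in $L^1$ of the intensity measure, with uniform bounds. The corresponding sources then converge in every $L^p$.

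\begin{lemma}\label{l.ratio}
Let $R\ge64r$. Let $X,X'$ be sources in $\Lambda_r(x)$, and let $Y,Y'$ be products of sources and conjugates of sources outside $\Lambda_R(x)$. Then
\[
\E[XY]\,\E[X'Y']=e^{O((r/R)^\alpha)}\,\E[XY']\,\E[X'Y].
\]
This holds in the continuum, and on the lattice uniformly in $\delta\le r$.
\end{lemma}

The lattice statement is proved in Appendix~\ref{s.app}. The continuum one follows by the approximations above.

For a continuum source $X$ near $x$, the lemma allows us to define
\[
\sa(X):=\lim\E[XY]\big/\E[S_1(x)Y].
\]
The limit is taken as the support of $Y$ recedes to infinity, with nonzero denominator. This functional is additive and monotone. It is rotation invariant because $F^\circ$ is. In the setting of the lemma, if $\sa(X')>0$,
\begin{equation}\label{e.replace}
\E[XY]=e^{O((r/R)^\alpha)}\,\frac{\sa(X)}{\sa(X')}\,\E[X'Y].
\end{equation}
Put $\sa(F)=\sa(O_F)$, extended linearly to complex $F$. Scale invariance gives $\sa(F_r)=\sa(F^\circ_r)\,\sa(F)$. The continuous function $r\mapsto\sa(F^\circ_r)$ is thus multiplicative, so it equals $r^{\Delta'}$ for some $\Delta'$.

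By~\eqref{e.replace}, replacing $S_\eps(x_i)$ with $S_{\eps'}(x_i)$, $\eps'<\eps$, multiplies a correlation by $(\eps'/\eps)^{\Delta'}e^{O(\eps^\alpha)}$. Hence the limit
\[
\tilde G_\xi(x):=\lim_{\eps\to0}\eps^{-n\Delta'}\,\E\Big[\prod_iS_\eps(x_i)^{\xi_i}\Big]
\]
exists locally uniformly, and it is positive and continuous. We normalize $F^\circ$ so that $\tilde G_{+-}(0,1)=1$.

By RSW and mixing, $\E[S_\eps(0)\overline{S_\eps(1)}]$ is comparable to the square of the limiting probability of an open arm from scale $\eps$ to scale $1$. By Theorem~\ref{t.cle} and~\cite{SSW}, this probability has exponent $(8-\kappa)(3\kappa-8)/(32\kappa)$ with $\kappa=24/5$, which equals $2/15$. Therefore $\Delta'=\Delta$. The existence of $W_F$ and both limits in~\eqref{A} follow from~\eqref{e.replace} in the same way, with $\tilde G_\xi$ in place of $G_\xi$ and with $\sbb(F')=\lim r^{-\Delta}B(F',F^\circ_r)$.

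Next, let $\varphi$ be conformal or anticonformal near $x$, and transport $S_\eps(x)$ by $\varphi$. For a curve of size $\eps$ around $x$, the map multiplies the conformal radius by $|\varphi'(x)|$ and the capacity by $(1+o(1))|\varphi'(x)|$. So the weight of the transported source is within $o(1)$, in the supremum norm, of that of $S_{\eps|\varphi'(x)|}(\varphi(x))$. Consequently,
\begin{equation}\label{e.transport}
\sa\big(S_\eps(x)\text{ transported by }\varphi\big)=(1+o(1))\,\big(\eps|\varphi'(x)|\big)^\Delta .
\end{equation}
Together with~\eqref{e.replace} and the M\"obius invariance of $\E$, this proves that $\tilde G_\xi$ is covariant.

It remains to see that $G_\xi$ exists and equals $\tilde G_\xi$. Let $X(x)$ be the translate to $x$ of a continuous approximation of $S_\eps(0)$. On the lattice, Lemma~\ref{l.ratio} lets us replace each $X(x_i)$ with $\sigma_{x_i}$. The cost is $e^{O(\eps^\alpha)}$ times a factor that depends only on $X$ and $\delta$. Doing this for $n$ points and for the two points $0,1$ eliminates that factor:
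\[
\frac{\E_\delta[\prod_i\sigma_{x_i}^{\xi_i}]}{\varrho(\delta)^{n/2}}=e^{O(\eps^\alpha)}\,\frac{\E_\delta[\prod_iX(x_i)^{\xi_i}]}{\E_\delta[X(0)\overline{X(1)}]^{n/2}} .
\]
Let $\delta\to0$, then $X\to S_\eps$, and then $\eps\to0$. The right side tends to $\tilde G_\xi(x)$. The argument applies along any convergent sequence of configurations $x$, so the convergence is locally uniform.

\subsection{Derivation of (\ref{B}): the sum over colors}\label{s.B}

Condition on the spins and edges along a horizontal line of vertices. The configurations of spins and edges above and below the line are then independent, and their laws are mirror images. So if $X$ depends on the upper half-plane and $X^\dagger$ is its reflection, we have $\E_\delta[\overline{X^\dagger}X]\ge0$.

This passes to the continuum for polynomials in sources and their conjugates. By M\"obius invariance, we conclude that
\begin{equation}\label{e.RP}
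\E\big[\,\overline{X\circ\theta}\;X\big]\ge0
\end{equation}
for all such polynomials $X$ supported in the open unit disk. In particular, $B$ is Hermitian and nonnegative. Note that the sum over colors cancels every pair of loops in $B(F',F)$, except the pairs that bound the same cluster.

With $Y=\prod_{j\ge2}S_\eps(y_j)^{\xi_j}$, the Cauchy--Schwarz inequality for~\eqref{e.RP} gives
\[
|\E[O_FY]|^2\le B(F,F)\,\E\big[Y\,\overline{Y\circ\theta}\,\big].
\]
By~\eqref{e.replace} and~\eqref{e.transport}, the last factor is $O(\eps^{2(n-1)\Delta})$, locally uniformly in $y$. This proves~\eqref{B}.

\subsection{Derivation of (\ref{C}): the Virasoro action on loops}\label{s.C}

For $v=\lambda z^{k+1}$ with flow $\varphi_t$, set $X_vF(\eta)=\frac{d}{dt}F(\varphi_t\eta)|_{t=0}$. Expand $v(f(u))/(uf'(u))=\sum_jb_ju^j$ at $u=0$. Suppose first that $\eta$ is analytic. Matching the normal displacements on the unit circle gives the classical formula
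\[
\dot f(u)=uf'(u)\Big(\Re b_0+\sum_{j\ge1}(b_j+\bar b_{-j})\,u^j\Big),
\]
and there is an analogous formula for $g$.

Each $b_j$ is a polynomial in the coefficients of $f$ and in $1/f'(0)$, and so is each $P_k$. Hence $X_v$ and multiplication by $P_k$ preserve $\cF$. Analytic curves are dense among Jordan curves, and the elements of $\cF$ are bounded and continuous under uniform convergence of curves. So the identity $F(\varphi_t\eta)=F(\eta)+\int_0^tX_vF(\varphi_s\eta)\,ds$ extends to all curves. The same is true of $[X_v,X_{\tilde v}]=X_{v\tilde v'-\tilde vv'}$. In particular, difference quotients along flows converge uniformly.

Write $X_{\lambda z^{k+1}}=\lambda\cL_k+\bar\lambda\bar\cL_k$, so that $[\cL_m,\cL_k]=(k-m)\cL_{m+k}$. Define
\[
L_k:=-\cL_k+\tfrac{\cc}{12}P_k,\qquad \bar L_k:=-\bar\cL_k+\tfrac{\cc}{12}\bar P_k .
\]
Let $m\ge0$. The flow of $v=\lambda z^{m+1}$ is conformal inside $\eta$ and fixes $0$. The chain rule for the Schwarzian therefore shows that $T=\mathcal S[f^{-1}]$ satisfies $X_vT=-(vT'+2v'T+v''')$. Taking residues,
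\[
\cL_mP_k=-(m-k)P_{m+k}-(m^3-m)\mathbf 1_{m+k=0}.
\]
Since $P_m=0$, we have $[L_m,L_k]=(k-m)\cL_{m+k}-\frac{\cc}{12}\cL_mP_k$, and this is~\eqref{e.vir}.

The relation $L_k(F_r)=r^k(L_kF)_r$ follows by scaling. Finally, $L_0+\bar L_0$ generates the dilations $F\mapsto F_r$, and $i(L_0-\bar L_0)$ generates the rotations. Differentiating $\sa(F_r)=r^\Delta\sa(F)$ and the rotation invariance of $\sa$ gives $\sa(L_0F)=\frac\Delta2\sa(F)$.

\subsection{Derivation of (\ref{D}): deforming the exterior of a loop}\label{s.D}

Let $\ell$ be a loop in the sum $O_F$, and let $U$ be the exterior of $\eta_\ell$. Fix a countable dense set of points, and send its first point on the dual side of $\ell$ to infinity by a M\"obius map. Then $U$ becomes a component surrounded by $\ell$. By Theorem~\ref{t.cle}, given $\ell$, the loops in $U$ form a nested $\CLE_{24/5}$. Those not separated from $\partial U$ by another loop have the color of $\ell$.

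Denote by $\E_U$ the law of this colored ensemble with a uniform boundary color $\beta$. It is conformally invariant. For any product $H$ of sources and conjugates outside the closed unit disk, we obtain
\begin{equation}\label{e.markov}
\E[O_FH]=\tfrac12\int F(\eta)\,\E_{\mathrm{ext}(\eta)}[\beta H]\,\mu(d\eta).
\end{equation}
The factor $\frac12$ accounts for the choice of the primal side.

Let $k\ge1$, and let $\varphi_t$ be the flow of $v=\lambda z^{1-k}$. For small $t$, it is conformal on the exterior of every curve in the support of $F$. Set $V_tF:=(F/\rho_t)\circ\varphi_t^{-1}$. By Theorem~\ref{t.loop}, the image of $F\mu$ under $\varphi_t$ is $(V_tF)\mu$. So~\eqref{e.markov} and the conformal invariance of $\E_U$ give
\begin{equation}\label{e.invariance}
\E[O_FH]=\E\big[O_{V_tF}\;H\circ\varphi_t^{-1}\big].
\end{equation}
Moreover, in the supremum norm,
\[
\tfrac{d}{dt}V_tF\big|_{t=0}=-X_vF+\tfrac{\cc}6\Re(\lambda P_{-k})F=(\lambda L_{-k}+\bar\lambda\bar L_{-k})F .
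\]

First take $H=\overline{O_{F'}\circ\theta}$. The flow $\theta\varphi_t\theta$ has vector field $-\bar\lambda z^{k+1}$. It moves $F'$ with derivative $X_{\bar\lambda z^{k+1}}F'=-(\bar\lambda L_k+\lambda\bar L_k)F'$, since $P_k=0$. Differentiating~\eqref{e.invariance} gives
\[
B\big(F',(\lambda L_{-k}+\bar\lambda\bar L_{-k})F\big)=B\big((\bar\lambda L_k+\lambda\bar L_k)F',F\big).
\]
Comparing the coefficients of $\lambda$ proves the first identity in~\eqref{D}.

Now take $H=\prod_{j\ge2}S_\eps(y_j)^{\xi_j}$ and let $\eps\to0$. By~\eqref{e.replace} and~\eqref{e.transport}, the identity~\eqref{e.invariance} becomes
\[
W_F(y)=\prod_{j\ge2}|\varphi_t'(y_j)|^\Delta\;W_{V_tF}(\varphi_t(y)).
\]
Integrate against a smooth compactly supported function of $y$, differentiate at $t=0$, and take the coefficient of $\lambda$. This gives
\[
W_{L_{-k}F}+\sum_{j\ge2}\big(y_j^{1-k}\partial_{y_j}+(1-k)h\,y_j^{-k}\big)W_F=0,
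\]
which is the second identity in~\eqref{D}. The proof of Theorem~\ref{t.bpz} is complete.

\section{Proofs of Theorems~\ref{t.four} and~\ref{t.all}}

\subsection{Fusion of two spins}

\begin{lemma}\label{l.fuse}
Let $n\ge3$ and $d=|x_{12}|$. As $x_1\to x_2$,
\begin{align*}
d^{2\Delta}G_\xi(x)&\longrightarrow G_{\xi_3\dots\xi_n}(x_3,\dots,x_n)&&\text{if }\xi_1=-\xi_2,\\
d^{\Delta}G_\xi(x)&\longrightarrow\mathsf C\,G_{-\xi_2,\xi_3\dots\xi_n}(x_2,\dots,x_n)&&\text{if }\xi_1=\xi_2.
\end{align*}
\end{lemma}

\begin{proof}
We work on the lattice with $\delta\ll d$. Boxes are centered at $x_2$, and by scaling we may assume that $x_3,\dots,x_n\notin\Lambda_2$.

Suppose that $\xi_1=-\xi_2$. Let $\mathcal A$ be the event that $x_1\leftrightarrow x_2$ in $\Lambda_{d^{2/3}}$. Let $\cN'$ be the event that the other charges form neutral clusters using only edges outside $\Lambda_{d^{1/3}}$. Then $\mathcal A\cap\cN'\subset\cN$. On $\cN\setminus(\mathcal A\cap\cN')$ there is an arm from each point, and in addition an open crossing of $\Lambda_{d^{2/3}}\setminus\Lambda_{2d}$ or of $\Lambda_1\setminus\Lambda_{d^{1/3}}$. By RSW and mixing,
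\[
\phi_\delta[\cN]=(1+O(d^\alpha))\,\phi_\delta[\mathcal A]\,\phi_\delta[\cN'].
\]
For the same reason, the last two factors are within $1+O(d^\alpha)$ of the two-point and $(n-2)$-point correlations.

Suppose now that $\xi_1=\xi_2=1$. On $\cN$, an open path joins the pair to another point. If $x_1$ and $x_2$ are not connected in $\Lambda_{\sqrt d}$, then there is also a dual crossing of $\Lambda_{\sqrt d}\setminus\Lambda_{2d}$. By FKG, RSW and mixing, this case has relative probability $O(d^\alpha)$. We may therefore replace $\sigma_{x_1}\sigma_{x_2}$ with $\mathbf 1\{x_1\leftrightarrow x_2\text{ in }\Lambda_{\sqrt d}\}\,\bar\sigma_{x_2}$, which is the conjugate of a source. By Lemma~\ref{l.ratio}, replacing this with $\bar\sigma_{x_2}$ multiplies the correlation by a factor that does not depend on the other spins, up to $1+O(d^\alpha)$. The case $n=3$ identifies the factor.
\end{proof}

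\subsection{The four-point function}

\begin{proof}[Proof of Theorem~\ref{t.four}]
For $n=4$, covariance gives $G_\xi=|x_{13}x_{24}|^{-4h}\mathsf g_\xi(z)$. The equation $\chi^{(2)}G_\xi=0$ becomes a linear ordinary differential equation in $z$. It has order $6$, is regular on $\C\setminus\{0,1\}$, and does not depend on $\xi$. We denote its space of local holomorphic solutions by $\mathcal V$.

We first exhibit $\mathcal V$ as a sum over neutral charge assignments, following~\cite{ZF}. Let $\Psi$ be a solution of the Knizhnik--Zamolodchikov equations
\[
5\,\partial_{x_i}\Psi=\sum_{j\ne i}\frac{\Pi_{ij}-\frac12}{x_{ij}}\,\Psi
\]
with values in the two-dimensional $\mathfrak{sl}_2$-invariant part of $(\C^2)^{\otimes4}$. Here $\Pi_{ij}$ exchanges two factors. For $\zeta\in\{\pm1\}^4$ with $\sum_i\zeta_i=0$, let $\Psi_\zeta$ be the corresponding component, and put
\[
K_\zeta:=\Psi_\zeta\prod_{i<j}x_{ij}^{-\zeta_i\zeta_j/6}.
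\]
By~\cite{TK}, $\Psi$ is a four-point function of spin-$\frac12$ vertex operators for affine $\mathfrak{sl}_2$ at level $3$. On the spin-$\frac12$ module, the Sugawara construction for $\mathfrak{sl}_2$ minus that for its Cartan subalgebra is a unitary Virasoro action~\cite{GKO}. Its central charge is $\frac95-1=\frac45$. The two top vectors have weight $\frac3{20}-\frac1{12}=\frac1{15}$, so by unitarity $\chi$ annihilates them. The product in $K_\zeta$ removes the Cartan factor. The Ward identities then show that $K_\zeta$ is M\"obius covariant with weight $h$ and solves $\chi^{(i)}K_\zeta=0$. Hence these functions define a subspace $\mathcal V_\zeta\subset\mathcal V$.

The exponents of $\Psi$ at $x_{ij}=0$ are $-\frac3{10}$ for the singlet and $\frac1{10}$ for the triplet. The singlet has no component with $\zeta_i=\zeta_j$. So the exponents of $K_\zeta$ are
\begin{equation}\label{e.exp}
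-\tfrac2{15},\ \tfrac4{15}\quad\text{if }\zeta_i=-\zeta_j,\qquad\qquad -\tfrac1{15},\ \tfrac8{15}\quad\text{if }\zeta_i=\zeta_j .
\end{equation}
The value $\frac8{15}$ is a priori a lower bound, but the Fuchs relation is already saturated by these values. Thus $\mathcal V_\zeta$ is the solution space of a Riemann equation. For $\zeta=(+,-,+,-)$, it is spanned by
\[
u_1=\frac{{}_2F_1(-\frac15,\frac25;\frac35;z)}{(z(1-z))^{2/15}},\qquad u_2=\frac{z^{2/5}\,{}_2F_1(\frac15,\frac45;\frac75;z)}{(z(1-z))^{2/15}}.
\]
Its monodromy is irreducible, since none of $-\frac15,\frac25,\frac45,\frac15$ is an integer.

Up to a global sign, there are three choices of $\zeta$. By~\eqref{e.exp}, the three spaces have different local monodromy eigenvalues, so they are pairwise non-isomorphic. Counting dimensions, $\mathcal V=\bigoplus_\zeta\mathcal V_\zeta$.

The function $\mathsf g_\xi$ solves the equation and its conjugate, and it is single-valued. It is therefore a monodromy-invariant element of $\mathcal V\otimes\overline{\mathcal V}$. The local eigenvalues have modulus one. So by Schur's lemma, $\mathcal V_\zeta\otimes\overline{\mathcal V}_{\zeta'}$ has no invariant for $\zeta\ne\pm\zeta'$, and has at most one up to scale for $\zeta=\zeta'$. For $\zeta=(+,-,+,-)$, Gauss's connection formulas show that
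\[
\mathsf h:=|u_1|^2+\tfrac14\mathsf C_*^2\,|u_2|^2
\]
is invariant, where $\mathsf C_*^2$ is the ratio of Gamma functions in the statement. The space is preserved by $z\mapsto1-z$, so evaluating at $z=\frac12$ gives $\mathsf h(1-z)=\mathsf h(z)$.

Let $H_\zeta(x)$ be $|x_{13}x_{24}|^{-4h}\mathsf h(z)$ for this $\zeta$, and the function obtained by permuting the points for the other two. We have shown that $G_\xi=\sum_\zeta a_\zeta H_\zeta$. Multiply by $|x_{1j}|^{2\Delta}$ and let $x_1\to x_j$. Lemma~\ref{l.fuse} gives
\[
\sum_{\zeta:\ \zeta_j=-\zeta_1}a_\zeta=\mathbf 1_{\xi_j=-\xi_1},\qquad j=2,3,4 .
\]
This system is invertible. Hence only the sector $\zeta=\xi$ survives, and $G_\xi=H_\xi$.

Finally, let $x_1\to x_3$. Lemma~\ref{l.fuse} gives $\mathsf h(z)\sim\mathsf C^2|z|^{-2/15}$ as $z\to\infty$. The connection formula at infinity gives the coefficient $(\tau+\tau^2)\mathsf C_*^2$, where $\tau=\sin\frac\pi5/\sin\frac{2\pi}5$. Since $\tau+\tau^2=1$, we conclude that $\mathsf C=\mathsf C_*$.
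\end{proof}

\subsection{Higher functions}

\begin{proof}[Proof of Theorem~\ref{t.all}]
\emph{The expansions.} By~\eqref{e.RP}, there is a Hilbert space with a vector for each configuration of charges in the unit disk. The inner product of two such vectors is the function $G$ in which one configuration is reflected by $\theta$ and has its charges reversed, with the appropriate covariance factors.

Let $\Phi(w)$ be the vector for the charges $\xi_2$ at $0$ and $\xi_1$ at $w$. Then $\langle\Phi(w'),\Phi(w)\rangle$ is a four-point function of the cross-ratio $u=w\bar w'$. By Theorem~\ref{t.four}, it equals
\[
\sum_{p,j,k}c_{pjk}\,|u|^p\,u^j\bar u^k,\qquad0<|u|<1 .
\]
Here $j,k\ge0$, and $p$ takes the two values in the relevant line of~\eqref{e.ope}. The monomials are distinct characters of the multiplicative semigroup $\{0<|u|<1\}$, and the kernel is positive semidefinite. By uniqueness in the Bochner--Widder representation, all $c_{pjk}\ge0$. Therefore
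\[
\Phi(w)=\sum_{p,j,k}|w|^p\,w^j\bar w^k\,v_{pjk}
\]
with orthogonal vectors of squared norms $c_{pjk}$.

After an affine map, $x_2=0$ and $x_3,\dots,x_n$ lie outside the closed unit disk. Then $G_\xi$ is the inner product of $\Phi(w)$ with the vector formed by the reflections of these points. That vector is real-analytic in the points, because its Gram kernel is. This gives the form of~\eqref{e.ope}, and Lemma~\ref{l.fuse} gives the value of $A$ at $w=0$.

\emph{Uniqueness.} The case $n=2$ follows from covariance. Let $n\ge3$, and let $R$ be the difference of two solutions that agree for fewer points. We call a pair of points \emph{like} if their charges are equal, and \emph{unlike} otherwise.

Near a like diagonal, $R=|w|^{-2/15}A+|w|^{16/15}A'$ with $A|_{w=0}=0$. The two terms solve~\eqref{e.bpz} separately, since their exponents differ by an amount that is not an even integer. The operator $\chi^{(1)}$ sends $w^s\psi(x_2,\dots,x_n)$ to $I(s)w^{s-6}\psi$ plus higher powers of $w$, where the polynomial $I$ does not depend on $n$. The case $n=4$ and~\eqref{e.exp} show that $-\frac1{15}$ is the only root of $I$ in $-\frac1{15}+\Z$. Using both equations in~\eqref{e.bpz}, we see by induction that all Taylor coefficients of $A$ in $(w,\bar w)$ vanish. Thus $A=0$.

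The holomorphic equations, together with translation invariance, reduce every derivative to those of order at most $5$ in each variable. So their solution space is finite-dimensional, and solutions continue along every path that avoids the diagonals. Locally we can write $R=\sum_aK_a\overline{K'_a}$ with holomorphic solutions $K_a,K_a'$ and a minimal number of terms.

The span $\mathcal K$ of the $K_a$ is invariant under monodromy, and its elements are homogeneous of degree $-nh$. By the above and by~\eqref{e.ope}, every $K\in\mathcal K$ is $w^{8/15}$ times a holomorphic function near a like diagonal. Near an unlike diagonal, it is a combination of $w^{-2/15}$ and $w^{4/15}$ with holomorphic coefficients. Set
\[
\hat K:=K\prod_{\text{like}}x_{ij}^{-8/15}\prod_{\text{unlike}}x_{ij}^{2/15}.
\]
These functions have no monodromy around the like diagonals. Their monodromy therefore factors through the fundamental group of the complement of the unlike diagonals in $\C^n$.

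The unlike pairs form a bipartite graph, which has no triangle. Hence no three unlike diagonals meet in codimension two, and a generic plane meets them in lines in general position. By the theorems of Zariski and Hattori~\cite{Ha}, the fundamental group is abelian. If $R\ne0$, there is thus a common eigenvector $\hat K\ne0$.

Near each unlike diagonal, this eigenvector is either holomorphic or $w^{2/5}$ times a holomorphic function. Divide out these powers. The result is single-valued and holomorphic outside a set of codimension two, so it is entire. Let $n_\pm$ be the number of charges $\pm1$. The degree of this homogeneous function is at most
\[
\tfrac1{15}\big(-n-4n_+(n_+-1)-4n_-(n_--1)+2n_+n_-\big)\le\tfrac15\big(n_++n_--n_+^2-n_-^2\big).
\]
This is negative for $n\ge3$, so the function is zero. This contradiction shows that $R=0$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{l.ratio} on the lattice}\label{s.app}

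The argument is a version of the one-arm coupling of~\cite{GPS}. Boxes are centered at $x$, and $\phi=\phi_\delta$.

An \emph{inner datum} $\si$ is a configuration in $\Lambda_r$ together with a vertex $s\in\Lambda_r$ of charge $1$. An \emph{outer datum} $\so$ at scale $\rho$ is a configuration outside $\Lambda_\rho$ together with finitely many charges outside $\Lambda_\rho$, whose total is $-1$ modulo $3$. Put $p(\si,\so):=\phi[\si,\cN\,|\,\so]$. We discard the data for which $p$ vanishes identically.

By summing over colors, $\E_\delta[XY]$ is the integral of $p$ against the product of two positive measures, one determined by $X$ and the other by $Y$. Fix $\si$ and $\si'$, and let $m_\rho$ and $M_\rho$ be the infimum and supremum of $p(\si,\so)/p(\si',\so)$ over the outer data at scale $\rho$. It suffices to show that, for $\rho\ge2r$,
\begin{equation}\label{e.contract}
M_{32\rho}\le C\,m_{32\rho}\qquad\text{and}\qquad M_{32\rho}-m_{32\rho}\le(1-c)(M_\rho-m_\rho),
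\end{equation}
with absolute constants $C,c>0$. Indeed, $m_\rho$ is nondecreasing in $\rho$ and $M_\rho$ is nonincreasing, so iterating gives $M_R/m_R=1+O((r/R)^\alpha)$.

Let $\so$ be an outer datum at scale $32\rho$. Let $\cN^{\mathrm{out}}$ be the event that all clusters are neutral after $\Lambda_{8\rho}$ is contracted to one vertex of charge $1$. It is increasing, and it depends only on the edges outside $\Lambda_{8\rho}$. Set
\[
t(\si):=\phi[\si,\,s\leftrightarrow\partial\Lambda_{2\rho}],\qquad y(\so):=\phi[\cN^{\mathrm{out}}\,|\,\so].
\]
Since $\cN\subset\{s\leftrightarrow\partial\Lambda_{2\rho}\}\cap\cN^{\mathrm{out}}$, mixing gives $p(\si,\so)\le C\,t(\si)\,y(\so)$.

Let $E_\gamma$ be the event that $\gamma$ is the outermost open circuit in $\Lambda_{4\rho}\setminus\Lambda_{2\rho}$ and is connected, within $\Lambda_{16\rho}$, to an open circuit in $\Lambda_{16\rho}\setminus\Lambda_{8\rho}$. On $E_\gamma$, we have $\cN=\{s\leftrightarrow\gamma\}\cap\cN^{\mathrm{out}}$. So the contribution of $E_\gamma$ to $p(\si,\so)$ is
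\[
\phi[E_\gamma\cap\cN^{\mathrm{out}}\,|\,\so]\;q_\si(\gamma),\qquad q_\si(\gamma):=\phi^{\mathrm{wired}}_{\mathrm{int}(\gamma)}[\si,\,s\leftrightarrow\gamma].
\]

Mixing, FKG and RSW give $q_\si(\gamma)\ge c\,t(\si)$ and $\sum_\gamma\phi[E_\gamma]\ge c$. Next, condition on the edges of $\Lambda_{4\rho}$ on and outside $\gamma$. Both $E_\gamma$ and $\cN^{\mathrm{out}}$ are increasing in the remaining edges, so FKG and mixing give
\[
\phi[E_\gamma\cap\cN^{\mathrm{out}}\,|\,\so]\ge c\,\phi[E_\gamma]\,y(\so).
\]
Hence $p(\si,\so)$ is comparable to $t(\si)y(\so)$, which proves the first bound in~\eqref{e.contract}.

For the second bound, reveal the edges of $\Lambda_{32\rho}\setminus\Lambda_\rho$, and group together the outcomes in each $E_\gamma$. This writes $p(\si,\so)/p(\si',\so)$ as a weighted average of numbers in $[m_\rho,M_\rho]$. The outcomes in $E_\gamma$ contribute the number $q_\si(\gamma)/q_{\si'}(\gamma)$, with weight at least $c\,\phi[E_\gamma]$. Neither this number nor this lower bound depends on $\so$, and the lower bounds sum to a positive constant. This proves the second bound in~\eqref{e.contract}. \qed

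\end{document}
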